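\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ques}[Thm]{Question}

\def\Q{{\mathbb Q}}
\def\Qb{{\overline{\mathbb Q}}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\CP{{\mathcal P}}
\def\CR{{\mathcal R}}
\def\CS{{\mathcal S}}
\def\CE{{\mathcal E}}
\def\s{\sigma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Cubic Involutions and Local Isomorphism]
{Cubic Involutions and Infinite Families of Locally Isomorphic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
B.~Mazur \cite{Mazur} conjectured that a projective variety over $\Q$
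has only finitely many companions, namely varieties which become
isomorphic to it over $\R$ and over every $\Q_p$. We show that this is
false, already for rational surfaces: over every number field there
are infinitely many non-isomorphic blow-ups of the plane which are
isomorphic over every completion.

The surfaces are blown up at the same points of a plane cubic, but in
different tangent directions.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a projective variety over a number field $k$. A variety
$V'$ over $k$ is called a \emph{companion} of $V$ if
$V'\otimes k_\nu \cong V\otimes k_\nu$ for every place $\nu$ of $k$,
the archimedean places included. Denote by $\CS(V)$ the set of
$k$-isomorphism classes of companions. A conic has no companion other
than itself, whereas Selmer's curve $3x^3+4y^3+5z^3=0$ is a
non-trivial companion of its Jacobian. In his article ``On the passage
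from local to global in number theory'' \cite{Mazur}, Mazur
conjectured that $\CS(V)$ is finite for every projective variety $V$
over $\Q$. For a curve of genus one, this amounts to the finiteness of
the Tate--Shafarevich group of the Jacobian.

The main tool for bounding $\CS(V)$ is a theorem of Borel and Serre
\cite{BS}, which gives finiteness whenever the automorphism group of
$V$ is a linear algebraic group. Building on it, Mazur deduced his
conjecture from the finiteness of Tate--Shafarevich groups of abelian
varieties, under finiteness hypotheses on the group of connected
components of the automorphism group.

These hypotheses do not always hold. Lesieutre \cite{Les} found a
variety whose automorphism group is discrete and not finitely
generated, and a variety with infinitely many forms split by a given
quadratic extension. Surfaces with infinitely many real forms were
then constructed by Dinh and Oguiso \cite{DO}, and rational ones by
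Dinh, Oguiso and Yu \cite{DOY}. But distinct real forms are told apart
at a single place, and for a similar reason one should not expect
companions from twisting along a cyclic extension (see
Remark~\ref{cyclic}). We know of no earlier example, in any dimension,
for which $\CS(V)$ is infinite.

We prove that such examples exist among blow-ups of the plane.

\begin{Thm}\label{main}
For every $N\geq 1$ there is an infinite family $\{V_i\}$ of smooth
projective surfaces over $\Q$, each obtained from $\PP^2_\Q$ by
successively blowing up closed points, such that

1. for every place $\nu$ of $\Q$, all the $V_i$ are isomorphic over
$\Q_\nu$;

2. if $i\neq j$, then $V_i$ and $V_j$ are not isomorphic over any
number field of degree at most $N$.
\end{Thm}

Thus the conjecture fails over $\Q$, and so does its analogue over any
number field. In Section~\ref{general} we deduce that it fails in
every dimension $\geq 2$, and in every stable birational class. The
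dimension cannot be lowered to $1$ unless some elliptic curve has an
infinite Tate--Shafarevich group, a question on which our examples
have no bearing.

\medskip

The construction resembles that of Lubotzky, Samuels and Vishne
\cite{LSV}, who obtained non-commensurable isospectral manifolds by
fixing the ramification points of a division algebra and varying its
invariants (see also \cite[\S 9]{PR}). In the present language their
idea reads as follows. Fix a finite non-empty set $T$ of primes. For
$e\in\{\pm1\}^T$ with $\sum e_p\equiv 0 \pmod 3$, let $D_e$ be the
division algebra of degree $3$ over $\Q$ which has invariant $e_p/3$
at $p\in T$ and is split elsewhere. Consider the product of
Severi--Brauer surfaces
\begin{equation}\label{Ye}
Y_e=\SB(D_e)\times \SB(D_e^{\mathrm{op}}).
\end{equation}
At each place $D_{e'}$ agrees with $D_e$ or with $D_e^{\mathrm{op}}$,
so all the $Y_e$ are companions. On the other hand, the kernel of
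$\Br(\Q)\to\Br(\Q(Y_e))$ is generated by $[D_e]$ \cite{Amitsur}, so
$Y_e$ determines $e$ up to sign. Two things make this work. There is a
symmetry which changes the invariants, and \emph{which symmetry to
apply is decided separately at each place}; and there is a rigidity
theorem which recovers the invariants globally, up to a finite group.

Division algebras can only give finite families, by the theorem of
Borel and Serre. In our construction, the
ramification points correspond to a finite set of points on the
cubic
\[
C:\quad y^2=f(x),\qquad f(x)=x^3+x+1,
\]
at which the plane is blown up. The invariants correspond to tangent
directions at some of these points, which are blown up next. In place
of $D\mapsto D^{\mathrm{op}}$ we use Cremona involutions which fix $C$
pointwise. Each of them reflects the invariants, so a product of two
is a translation, and now has infinite order. The rigidity comes from
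the following form of Noether's inequality, familiar from the
birational geometry of surfaces over non-closed fields (cf.\
\cite{Isk}).

\begin{Prop}\label{noether}
Let $\pi\colon V\to\PP^2$ and $\pi'\colon V'\to \PP^2$ be birational
morphisms from smooth projective surfaces over a number field $k$.
Assume that every closed point of $\PP^2_k$ over which $\pi$ is not an
isomorphism has degree at least $9$. Then for every $k$-isomorphism
$\phi\colon V\to V'$ there is $g\in\PGL_3(k)$ with $\pi'\phi=g\pi$.
\end{Prop}

We therefore need finitely many points of $C$, all of large degree,
such that at every place some of them become rational. Regard $C$ as
an elliptic curve with origin at infinity. Call a tuple
$P=(P_1,\dots,P_r)$ in $C(\Qb)$ a \emph{frame} of length $r$ if the
$P_i$ have infinite order, their $x$-coordinates are rational, and
their $y$-coordinates generate a field $M_P$ of degree $2^r$ over
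$\Q$. The arithmetic input is

\begin{Thm}\label{basic}
For every $r\geq 1$ there is a finite set $\CP$ of frames of length
$r$ such that every place of $\Q$ splits completely in $M_P$ for at
least one $P\in\CP$.
\end{Thm}

In \eqref{Ye}, one of the two classes $[D_e]\pm[D_{e'}]$ vanishes at
any given place. Theorem~\ref{basic} rests on the classical
counterpart of this for square classes: at almost every place one of
$a$, $b$, $ab$ is a square. Its proof is postponed to
Section~\ref{later}.

In Section~\ref{local} we construct the surfaces and show that they
are isomorphic over each field $M_P$, hence over each completion.
Section~\ref{global} proves Proposition~\ref{noether} and completes
the proof of Theorem~\ref{main}.

The involutions we use are classical. Blanc \cite{Blanc} lifted any
finite number of them to automorphisms of one rational surface, and
Bot \cite{Bot} used them to produce rational surfaces with arbitrarily
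many real forms. The idea of marking a tangent direction at a fixed
point of a large automorphism group, and then blowing up, comes from
\cite{Les} and \cite{DO}.

\section{Local isomorphisms}\label{local}

We work in characteristic zero, where a non-trivial translation has
infinite order. Also, all our surfaces are birational to each other.
So the following problems remain outside the reach of the method.

\begin{Ques}
Can a smooth projective variety over a global function field have
infinitely many companions? Can the companions of a smooth projective
variety over a number field fall into infinitely many birational
classes?
\end{Ques}

Let $c=(\xi,\eta)\in C(\Qb)$ be a point of infinite order, and let
$s=f'(\xi)/2\eta$ be the slope of $C$ at $c$. Every tangent direction
of the plane at $c$, other than that of $C$, is spanned by a unique
vector of the form
\begin{equation}\label{coord}
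z\cdot(1,s)+(0,1).
\end{equation}
We use $z$ as an affine coordinate on the exceptional curve $E_c$ of
the blow-up at $c$. This choice is compatible with the Galois action.
The line joining $c$ to a point $p=(x,y)$ of $C$ has coordinate
\[
a_c(p)=\frac{x-\xi}{y-\eta-s(x-\xi)}.
\]
The rational function $a_c$ on $C$ has exactly two poles, at $c$ and
at $-2c$.

Now let $p\in C(\Qb)$, with $3p\neq 0$. A general line through $p$
meets $C$ in two more points, and has a unique involution fixing both.
These involutions fit together to a birational involution $\s_p$ of
$\PP^2$, which is defined over $\Q(p)$ and restricts to the identity
on $C$. Let
\[
B_p=\{p\}\cup\{q\in C(\Qb) : 2q=-p\}.
\]
This set consists of $p$ and the four other points of $C$ whose
tangent passes through $p$. The first assertion of the next lemma is
in \cite{Blanc}; we include the short proof.

\begin{Lem}\label{invol}
Let $\Sigma\subset C(\Qb)$ be a finite Galois-stable set containing
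$B_p$, and let $X$ be the blow-up of $\PP^2_\Q$ at $\Sigma$. Then
$\s_p$ lifts to an automorphism of $X\otimes\Q(p)$. If
$c\in\Sigma\setminus B_p$ has infinite order, this automorphism
preserves $E_c$ and acts on it by
\[
z\longmapsto 2a_c(p)-z .
\]
\end{Lem}

\begin{proof}
The lift is a birational map defined over $\Q(p)$, so we may check the
assertions over $\Qb$. Choose homogeneous coordinates $(u:v:w)$ with
$p=(0:0:1)$. The equation of $C$ becomes $Lw^2+2Qw+K=0$, where $L\neq
0$, $Q$ and $K$ are forms in $u,v$ of degrees $1$, $2$ and $3$. Then
\[
\s_p(u:v:w)=\bigl(u(Lw+Q):v(Lw+Q):-(Qw+K)\bigr).
\]
A common factor of these three cubics would divide $Lw+Q$ and $Qw+K$,
hence also the irreducible equation of $C$; so there is none. The
cubics vanish to order at least $2$ at $p$. They also vanish at the
other four points of $B_p$, where $w$ is a double root of
$Lw^2+2Qw+K$. For a birational map of degree $3$, the squares of the
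multiplicities of all base points, including infinitely near ones, add
up to $3^2-1=2^2+4$. Hence there are no further base points.

Let $\pi\colon X_p\to\PP^2$ be the blow-up at $B_p$. We have shown
that $\s_p\pi$ is a morphism. Its inverse is undefined at the five
points of $B_p$, since $\s_p^{-1}=\s_p$ is undefined there. So
$\s_p\pi$ factors through $\pi$ \cite[Proposition~II.8]{Beau}. The
resulting birational morphism $X_p\to X_p$ is an isomorphism, by
comparison of Picard numbers. It fixes the strict transform of $C$
pointwise, and in particular the points of $\Sigma\setminus B_p$, so
it lifts to $X$.

Finally let $c\notin B_p$. The line $pc$ is transversal to $C$ at $c$,
so $Q^2-LK=(Lw+Q)^2\neq0$ at $c$. Therefore $\s_p$ restricts to a
non-trivial involution of this line. The differential of $\s_p$ at $c$
is thus $+1$ along $C$ and $-1$ along $pc$. Writing $a=a_c(p)$, it
takes the vector \eqref{coord} to
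\[
(z-a)(1,s)-\bigl(a(1,s)+(0,1)\bigr)
=-\bigl((2a-z)(1,s)+(0,1)\bigr). \qedhere
\]
\end{proof}

Fix $r\geq4$, and a set $\CP$ of frames as in Theorem~\ref{basic}. For
$P\in\CP$, the group $\Gal(M_P/\Q)=\{\pm1\}^r$ acts by changing the
signs of $P_1,\dots,P_r$. These points are independent over $\Z$: from
a relation $\sum n_iP_i=0$ and one of its conjugates we get
$2n_iP_i=0$. It follows that
\[
O_P=\{e_1P_1+\dots+e_rP_r : e\in\{\pm1\}^r\}
\]
is a Galois orbit of $2^r$ points. For $R\in C(\Q)$, the translate
$O_P+R$ is again a Galois orbit. Each of its points generates $M_P$,
and has infinite order, since it differs from a conjugate by
$\pm2P_1$. There are infinitely many such translates, because
$2\cdot(0,1)=(\frac14,-\frac98)$ is not integral, so that $(0,1)$ has
infinite order by the Nagell--Lutz theorem.

Choose, once and for all, a point $c$ in one of the orbits $O_P$, and
let $F=\Q(c)$. For any $P\in\CP$ and all but finitely many $R\in
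C(\Q)$, no point of $O_P+R$ is conjugate to $c$ or to $-2c$. Call such
an $R$ \emph{admissible} for $P$, and put
\[
A_P(R)=\sum_{p\in O_P}a_c(p+R).
\]
Since $O_P+R$ is Galois-stable, every $\tau\in\Gal(\Qb/\Q)$ satisfies
\begin{equation}\label{equiv}
\tau\bigl(A_P(R)\bigr)=\sum_{p\in O_P}a_{\tau c}(p+R).
\end{equation}
In particular $A_P(R)\in F$. The point is that the field $F$ is the
same for all $P$.

\begin{Lem}\label{span}
For every $P\in\CP$, the differences $A_P(R)-A_P(R')$, with $R$ and
$R'$ admissible, span $F$ over $\Q$.
\end{Lem}

\begin{proof}
If not, there is $\lambda\in F^\times$ such that
$\Tr_{F/\Q}(\lambda A_P(R))$ does not depend on the admissible point
$R$. Consider the rational function
\[
h=\sum_{\tau\in\Gal(F/\Q)}\tau(\lambda)\,a_{\tau c}
\]
on $C$. We cannot have $c=-2\tau c$, as $\tau^2=1$ would then give
$3c=0$. So exactly one summand has a pole at $c$, and $h$ is not
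constant.

For a rational function $\varphi$ on $C$ let
$(\Delta_i\varphi)(R)=\varphi(R+P_i)+\varphi(R-P_i)$. If
$\Delta_i\varphi$ is constant, the finite set of poles of $\varphi$ is
invariant under translation by $2P_i$. This point has infinite order,
so $\varphi$ has no poles and is constant. Consequently
$\Delta_1\cdots\Delta_r h$ is not constant. But by \eqref{equiv},
\[
(\Delta_1\cdots\Delta_r h)(R)=\sum_{p\in O_P}h(p+R)
=\Tr_{F/\Q}(\lambda A_P(R))
\]
takes the same value at infinitely many points, a contradiction.
\end{proof}

We can now define the surfaces. For each $P\in\CP$, choose a finite
set $\CR_P$ of admissible points such that the elements
\begin{equation}\label{gens}
2\bigl(A_P(R)-A_P(R')\bigr),\qquad R,R'\in\CR_P,
\end{equation}
span $F$ over $\Q$. They generate an additive subgroup $\Lambda_P$ of
rank $[F:\Q]$. Since $\CP$ is finite, the intersection
\[
\Lambda=\bigcap_{P\in\CP}\Lambda_P
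\]
has the same rank, and in particular it is infinite.

Let $\Sigma$ be the union of the conjugates of $c$ and of the sets
$B_{p+R}$, for $P\in\CP$, $p\in O_P$ and $R\in\CR_P$. This is a finite
Galois-stable subset of $C(\Qb)$. By admissibility, none of the sets
$B_{p+R}$ contains a conjugate of $c$. Let $X$ be the blow-up of
$\PP^2_\Q$ at $\Sigma$. For $z\in F$, let $Z_z\subset X(\Qb)$ consist
of the points with coordinate $\tau(z)$ on $E_{\tau c}$, where $\tau$
ranges over $\Gal(F/\Q)$. Then $Z_z$ is a closed point of $X$. We
define $V_z$ to be the blow-up of $X$ at $Z_z$, a smooth projective
surface over $\Q$.

\begin{Prop}\label{lociso}
If $z\in\Lambda$, then $V_z\otimes M_P\cong V_0\otimes M_P$ for every
$P\in\CP$. Hence $V_z$ is a companion of $V_0$.
\end{Prop}

\begin{proof}
Let $R,R'\in\CR_P$. By Lemma~\ref{invol}, the product
\[
\gamma=\prod_{p\in O_P}\s_{p+R}\,\s_{p+R'},
\]
taken in any order of the set $O_P$, is an automorphism of
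$X\otimes M_P$. It acts on $E_{\tau c}$ as the translation by
\[
2\sum_{p\in O_P}\bigl(a_{\tau c}(p+R)-a_{\tau c}(p+R')\bigr).
\]
By \eqref{equiv} this is $\tau(t)$, where $t$ is the element
\eqref{gens}. Thus $\gamma(Z_{z'})=Z_{z'+t}$ for every $z'\in F$. The
elements $t$ generate $\Lambda_P$, which contains $z$, so some
automorphism of $X\otimes M_P$ takes $Z_0$ to $Z_z$. It lifts to an
isomorphism of the blow-ups.

By Theorem~\ref{basic}, every completion $\Q_\nu$ contains a copy of
one of the fields $M_P$. This gives the second assertion.
\end{proof}

Note that the Galois group permutes the factors of $\gamma$. This does
not affect the translation, which is why $\gamma$ carries a subscheme
defined over $\Q$ to another one. There is no reason for $\gamma$
itself to be defined over $\Q$, since the factors need not commute.

\section{Non-isomorphism}\label{global}

To separate the surfaces $V_z$ we must control all the isomorphisms
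between them, and not only those built from the involutions $\s_p$.
This is the purpose of the large degrees.

\begin{proof}[Proof of Proposition~\ref{noether}]
Over $\Qb$, the morphism $\pi$ is the blow-up of a finite set of
points $q$, some of which may be infinitely near. Let $H$ be the
pull-back of the class of a line, and $\CE_q$ the class of the total
transform of the exceptional curve of $q$. These classes form an
orthogonal basis of $\Pic(V\otimes\Qb)$, with $H^2=1$, $\CE_q^2=-1$
and $K_V=-3H+\sum\CE_q$. The group $\Gal(\Qb/k)$ permutes the $q$.
Each orbit maps onto an orbit in the plane, so it has at least $9$
elements.

Write the pull-back of a line under $\pi'\phi$ as
$H'=dH-\sum m_q\CE_q$. This class is nef and Galois-invariant, so
$d\geq0$, and the $m_q$ are non-negative and constant on orbits. From
$H'^2=1$ and $H'\cdot K_V=-3$ we get
\[
\sum m_q^2=d^2-1,\qquad \sum m_q=3(d-1).
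\]
The first equation gives $d\geq1$ and $9m_q^2\leq d^2$, that is,
$m_q\leq d/3$ for every $q$. Therefore
\[
d^2-1=\sum m_q^2\leq\frac d3\sum m_q=d^2-d .
\]
So $d=1$ and $H'=H$. The morphisms $\pi'\phi$ and $\pi$ are then given
by the same complete linear system, and differ by an element of
$\PGL_3(k)$.
\end{proof}

Let $G\leq\PGL_3(\Qb)$ be the stabilizer of the set $\Sigma$. This set
has at least $16$ points, no four of which are collinear, so it
contains four points in general position. Hence $G$ is finite. It acts
on $X\otimes\Qb$.

\begin{Prop}\label{noniso}
Let $k$ be a number field with $9[k:\Q]\leq 2^r$, and let $z,z'\in F$.
If $V_z\otimes k\cong V_{z'}\otimes k$, then $Z_{z'}=g(Z_z)$ for some
$g\in G$.
\end{Prop}

\begin{proof}
The point $c$ and the points $p+R$ have degree $2^r$ over $\Q$. If
$2q=-(p+R)$, then $\Q(q)\supseteq\Q(p+R)$. So every point of $\Sigma$
has degree at least $2^r$ over $\Q$, and at least $9$ over $k$. By
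Proposition~\ref{noether}, the given isomorphism covers a projective
transformation $g$.

For both surfaces, $\Sigma$ is the locus over which the map to the
plane is not an isomorphism. Therefore $g\in G$. The isomorphism then
covers the action of $g$ on $X$, and the loci over which $V_z\to X$
and $V_{z'}\to X$ are not isomorphisms are $Z_z$ and $Z_{z'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Given $N$, carry out the construction with $2^r\geq 9N$. Call $z,z'\in
\Lambda$ equivalent if $Z_z$ and $Z_{z'}$ are in the same orbit of
$G$. Since $Z_z$ determines $z$, every equivalence class has at most
$|G|$ elements. As $\Lambda$ is infinite, there are infinitely many
classes. Take the surfaces $V_z$, with one $z$ from each class. They
are isomorphic over every completion by Proposition~\ref{lociso}. By
Proposition~\ref{noniso}, no two of them are isomorphic over a field
of degree at most $N$.
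\end{proof}

\begin{Rem}\label{cyclic}
The dependence of the isomorphism on the place cannot be avoided.
Suppose that $V$ has a discrete automorphism group, that $V'$ is a
companion of $V$ over $\Q$, and that all the isomorphisms between them
over $\Qb$ are defined over a cyclic extension $M/\Q$. If $\ell$ is a
prime inert in $M$, an isomorphism over $\Q_\ell$ is defined over
$M\cap\Q_\ell=\Q$. So $V'\cong V$.
\end{Rem}

\section{Proof of Theorem \ref{basic}}\label{later}

We use Hilbert's irreducibility theorem in the following form
\cite[Chapter~3]{Serre}: if $h_1,\dots,h_m\in\Q(t)^\times$ are
independent modulo squares in $\Qb(t)$, and $M$ is a number field,
then for infinitely many integers $t$ the values $h_1(t),\dots,h_m(t)$
are independent modulo squares in $M$. We also use that $C$ has only
finitely many torsion points of degree at most $2$, by Northcott's
theorem. So for all but finitely many $x\in\Q$, the point
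$(x,\sqrt{f(x)})$ has infinite order.

The first step is to find three values of $f$ whose product is a
square. Identities of this kind are known from the problem of
constructing points on elliptic curves over finite fields, see
Ska{\l}ba \cite{Skalba} and Ulas \cite{Ulas}; we use a case of the one
in \cite{Ulas}. Put $u=f(t)$ and
\[
x_0=t,\qquad x_1=-\frac{u^2+u+1}{u^2+u},\qquad x_2=ux_1 .
\]
Since
\[
f(ux)-u^3f(x)=(1-u)\bigl((u^2+u)x+u^2+u+1\bigr),
\]
we have $f(x_2)=u^3f(x_1)$, and so
\begin{equation}\label{square}
f(x_0)f(x_1)f(x_2)=\bigl(u^2f(x_1)\bigr)^2 .
\end{equation}

At $t=-1$, the function $u+1=(t+1)(t^2-t+2)$ has a simple zero. Hence
$x_1$ and $x_2$ have simple poles there, and in particular they are
not constant. At this point $f(x_1)$ has a pole of order $3$, while
$f(x_0)$ is a unit. Moreover $f(x_0)$ is a polynomial of odd degree.
It follows that $f(x_0)$ and $f(x_1)$ are independent modulo squares
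in $\Qb(t)$.

We may therefore choose integers $t_1,\dots,t_r$, one after the other,
with the following two properties. Writing $d_{ij}=f(x_j(t_i))$, the
$2r$ numbers $d_{i0},d_{i1}$ are independent modulo squares in $\Q$;
and the $3r$ points
\[
P_{ij}=\bigl(x_j(t_i),\sqrt{d_{ij}}\,\bigr),
\qquad 1\leq i\leq r,\quad 0\leq j\leq2,
\]
have infinite order. By \eqref{square}, $d_{i2}$ is $d_{i0}d_{i1}$
times a non-zero square. So for every function
$j\colon\{1,\dots,r\}\to\{0,1,2\}$, the tuple
$(P_{1,j(1)},\dots,P_{r,j(r)})$ is a frame.

Let $\ell$ be an odd prime at which all the $d_{ij}$ are units. For
each $i$, the Legendre symbols of $d_{i0},d_{i1},d_{i2}$ have product
$1$, so they are not all equal to $-1$. Choose $j(i)$ such that
$d_{i,j(i)}$ is a square in $\Q_\ell$. Then $\ell$ splits completely
in the field of the corresponding frame.

These $3^r$ frames take care of all the places except for the real
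place and a finite set of primes. One more frame will cover the rest.
Let $n$ be $8$ times the product of the remaining primes. For every
integer $t$, the number $f(nt^2)$ is positive and congruent to $1$
modulo $n$, so it is a square at each remaining place. The polynomial
$f(nt^2)$ has simple roots, because the roots of $f$ are simple and
non-zero. So there are integers $t'_1,\dots,t'_r$ for which the values
$f(n{t'_i}^2)$ are independent modulo squares in $\Q$, and the points
of $C$ with $x$-coordinates $n{t'_i}^2$ have infinite order. These
points form a frame, and all the remaining places split completely in
its field. This proves Theorem~\ref{basic}, with $|\CP|\leq3^r+1$.
\qed

\section{Generalization of Theorem \ref{main}}\label{general}

We conclude by showing that the examples survive multiplication by an
arbitrary variety. Let $k$ be a number field, and let $\{V_i\}$ be the
family of Theorem~\ref{main} for $N=[k:\Q]$, with scalars extended to
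$k$.

\begin{Thm}\label{product}
Let $Y$ be a smooth projective geometrically connected variety over
$k$. The varieties $V_i\times Y$ are companions of each other, and
fall into infinitely many isomorphism classes over $k$.
\end{Thm}

\begin{proof}
The first assertion is clear. For the second, let $W$ be one of these
varieties, let $N^1(W)$ be the real N\'eron--Severi space of
$W\otimes\Qb$, and let $\rho$ be its dimension. It suffices to show
that $W\cong V_i\times Y$ for at most $2^\rho$ indices $i$.

Fix an isomorphism for each such $i$. Since $V_i$ is rational, it
gives a decomposition $N^1(W)=N^1(V_i)\oplus N^1(Y)$. Let
$\epsilon_i$ be the projection on the first summand. Restricting to
the fibers, we see that both components of a nef class are nef. Hence
a generator of an extremal ray of the nef cone is an eigenvector of
$\epsilon_i$, with eigenvalue $0$ or $1$. The nef cone is closed,
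contains no line and has non-empty interior, so $N^1(W)$ has a basis
of such generators. This leaves at most $2^\rho$ possibilities for
$\epsilon_i$.

Suppose $\epsilon_i=\epsilon_j$. The curves contracted by $W\to V_i$
are those orthogonal to the image of $\epsilon_i$, so $W\to V_i$ and
$W\to V_j$ contract the same curves. Their fibers are connected and
projective, so each morphism is constant on the fibers of the other,
and factors uniquely through it. Therefore $V_i\cong V_j$ over $k$,
and $i=j$.
\end{proof}

Since $V_i\times Y$ is birational to $\PP^2\times Y$, we obtain

\begin{Cor}
Over every number field $k$ and in every dimension $\geq 2$, there is
a smooth projective $k$-rational variety with infinitely many
companions. Every smooth projective geometrically connected variety
over $k$ is stably birational to one with infinitely many companions.
\end{Cor}

The theorem also allows us to vary the tangent directions and the
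invariants of a division algebra at the same time.

\begin{Cor}
For every $m$ there is a smooth projective geometrically rational
variety of dimension $6$ over $\Q$, which has infinitely many
companions in each of $m$ distinct stable birational classes.
\end{Cor}

\begin{proof}
Take $T$ large enough for there to be $m$ vectors $e$ as in
\eqref{Ye}, no two of them equal or opposite. All the varieties
$V_i\times Y_e$ are companions of each other, and for fixed $e$ they
fall into infinitely many isomorphism classes by
Theorem~\ref{product}. The kernel of
$\Br(\Q)\to\Br(\Q(V_i\times Y_e))$ is a stable birational invariant.
It is generated by $[D_e]$, so it determines $e$ up to sign.
\end{proof}

\end{document}
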